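\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathcal X}
\newcommand{\OO}{\mathcal O}
\newcommand{\Td}{{\rm Td}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\ddc}{{\rm dd}^c}
\newcommand{\bq}{\mathbf q}
\newcommand{\bb}{\mathbf b}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Gluing of Quillen metrics and the limiting BCOV invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We compute the constant term in the asymptotic expansion of the BCOV invariant along any algebraic one-parameter degeneration of Calabi-Yau manifolds, in any dimension. On a semistable model it is the sum of BCOV invariants of the logarithmic components of the special fibre, of local terms on the double loci, of a volume term and of the logarithm of an explicit rational number. The proof rests on a gluing formula for Quillen metrics which holds for every hermitian vector bundle and allows crossings of any multiplicity.

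\textbf{R\'esum\'e.} Nous calculons le terme constant du d\'eveloppement asymptotique de l'invariant BCOV le long de toute d\'eg\'en\'erescence alg\'ebrique \`a un param\`etre de vari\'et\'es de Calabi-Yau, en toute dimension. Sur un mod\`ele semi-stable, c'est la somme d'invariants BCOV des composantes logarithmiques de la fibre sp\'eciale, de termes locaux sur les lieux doubles, d'un terme de volume et du logarithme d'un nombre rationnel explicite. La preuve repose sur une formule de recollement des m\'etriques de Quillen, valable pour tout fibr\'e hermitien et pour des croisements de multiplicit\'e quelconque.

\section{Introduction}
In \cite{BCOV}, M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa proposed a combination of holomorphic analytic torsions as the mirror of the count of genus one curves. H. Fang, Z. Lu and K.-I. Yoshikawa \cite{FLY} for threefolds, and D. Eriksson, G. Freixas i Montplet and C. Mourougane \cite{EFM} in general, turned it into an invariant of the complex structure of a Calabi-Yau manifold $X$. We write $\tau(X)$ for the logarithm of this BCOV invariant. Its $\ddc$ on the moduli space is known, so its determination depends on its behaviour at the boundary. More precisely, if $(X_t)$ is an algebraic one-parameter degeneration, it is shown in \cite{EFM} that
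\begin{equation}\label{expansion}
\tau(X_t)=\kappa\log|t|^2+\varrho\log\log|t|^{-2}+\tau_{\lim}+o(1).
\end{equation}
The rational numbers $\kappa$ and $\varrho$ are well understood (cf. \cite{EFM,EF}). The limiting invariant $\tau_{\lim}$ is defined in \cite[Section 6]{EFM} as a limit, and its interpretation is left open. The authors ask in particular how it is related to the torsion of open Calabi-Yau manifolds studied in \cite{CMR}. The problem we consider is to express $\tau_{\lim}$ by invariants of the special fibre.

For Quillen metrics, the corresponding problem was solved by J.-M. Bismut and J.-B. Bost \cite{BB} for nodal curves (see also \cite{Fi}), and by J.-M. Bismut \cite{Bi} in any dimension when at most two branches of the special fibre meet at a point. K.-I. Yoshikawa \cite{Yo} treated arbitrary singular fibres, but his expression for the limit involves Quillen metrics and integrals on the total space. Crossings of higher multiplicity cannot be avoided: at a large complex structure limit of $n$-folds, $n+1$ components of any semistable model meet.

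There is a second difficulty. Y. Zhang \cite{Zh} extended the BCOV invariant to manifolds with a meromorphic volume form, and L. Fu and Y. Zhang \cite{FZ} used this to prove birational invariance. Their construction excludes simple poles, and these are the poles which a volume form acquires on the components of a degeneration.

In this paper, we shall solve the problem for all algebraic degenerations. Let $X_0=D_1+\cdots+D_r$ be the special fibre of a semistable model. We obtain the following results.

(i). (Gluing of Quillen metrics) For any hermitian vector bundle, the renormalized limit of the Quillen metric is the product of Quillen metrics on the $D_i$ and of explicit integrals over the $D_i$ (Theorem~\ref{glueQ}).

(ii). (Logarithmic BCOV invariants) Each $D_i$, with its boundary and its volume form, defines a datum $\Xi_i$ which has a BCOV invariant $\tau(\Xi_i)$. It depends on auxiliary metrics only along the boundary, in an explicit way (Proposition~\ref{indep} and Definition~\ref{deftau}).

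(iii). (The limiting invariant) We have
\begin{displaymath}
\tau_{\lim}=\sum_i\tau(\Xi_i)-\frac1{12}\sum_{i<j}\gamma_{ij}+\frac{\chi(X_t)}{12}\log{\rm vol}-\log\nu
\end{displaymath}
(Theorem~\ref{main}). Here $\gamma_{ij}$ is a regularized integral over $D_i\cap D_j$ of the logarithm of the Hessian of $t$, the number ${\rm vol}$ is the volume of the residues of the volume form, and $\nu$ is an explicit positive rational number of topological nature. No constant is left undetermined.

As in \cite{Bi,Yo}, we start from the immersion formula of J.-M. Bismut and G. Lebeau \cite{BiL}, applied to the fibres in the total space. We apply it to the components as well. Two devices keep the secondary terms under control. We normalize Quillen metrics as in the homogeneous theory of J. I. Burgos Gil, G. Freixas i Montplet and R. Li\c tcanu \cite{BL,BFL2}, which removes the $R$-genus. We also replace metrics on tangent bundles by virtual metrics built from the logarithmic tangent bundle. The error terms are then integrals of logarithms against Chern forms, and the comparison reduces to identities between power series.

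\section{Virtual metrics and Quillen metrics}
In this section, we fix our conventions and recall the anomaly and immersion formulas in the form which we shall use. We put $\ddc=\ov\partial\partial/2\pi i$ and $\wt A(M)=\bigoplus_pA^{p,p}(M)/({\rm Im}\,\partial+{\rm Im}\,\ov\partial)$. An integral is the integral of the component of top degree. Isomorphisms between determinant lines are only considered up to sign.

Let $\phi$ be an invariant power series. A short exact sequence $\ov{\mathcal E}:0\to\ov E'\to\ov E\to\ov E''\to0$ of hermitian bundles has a Bott-Chern class $\wt\phi(\ov{\mathcal E})\in\wt A(M)$, with $\ddc\wt\phi(\ov{\mathcal E})=\phi(\ov E'\oplus\ov E'')-\phi(\ov E)$. A change of metrics from $h$ to $h'$, on one or several bundles, has a class $\wt\phi$ with $\ddc\wt\phi=\phi(h')-\phi(h)$. For a line bundle, $\wt c_1=-\log(h'/h)$. These classes commute with pull-back and satisfy $\wt{\phi\psi}=\wt\phi\,\psi(h')+\phi(h)\wt\psi$. They are also transitive: the class which compares a filtered bundle with the sum of its graded pieces can be computed through any intermediate steps (cf. \cite[I, Section 1]{BGS1} and \cite[Section 1]{GS2}). It follows that two constant metrics on a trivial bundle with the same determinant have vanishing classes $\wt\Td$ and $\wt c$.

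Let $Y_j\subset M$ be a smooth divisor, let $s_j$ be the canonical section of $L_j=\OO(Y_j)$, and choose a metric on $L_j$. We shall always write
\begin{displaymath}
\ell_j=\log|s_j|^2,\qquad x_j=c_1(\ov L_j),\qquad\text{so that}\quad\ddc\ell_j=\delta_{Y_j}-x_j.
\end{displaymath}
If $Y_1$ and $Y_2$ are transversal, $\ell_1$ and $\ell_2$ have compact support, and $\alpha$ is a closed form of pure type, then (cf. \cite[Section 2.2]{GS1})
\begin{equation}\label{star}
\int_M(\ell_1x_2-\ell_2x_1)\alpha=\int_{Y_2}\ell_1\alpha-\int_{Y_1}\ell_2\alpha.
\end{equation}

The next definition is a variant of the hermitian structures of \cite{BFL1}.

\begin{defn}\label{virtual}
A virtual metric $v$ on a vector bundle is a pair $(h,\theta)$, where $h$ is a hermitian metric and $\theta\in\wt A(M)$, modulo the relation $(h,\theta)\sim(h',\theta-\wt\Td(h,h'))$. Its Todd form is $\Td(v)=\Td(h)+\ddc\theta$. A metric $h$ is identified with $(h,0)$. If $v'=(h',\theta')$ and $v''=(h'',\theta'')$ are virtual metrics on the ends of a short exact sequence $\mathcal E$, their sum is the virtual metric
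\begin{displaymath}
v'+v''=\big(h,\ \wt\Td(\ov{\mathcal E})+\theta'\,\Td(h'')+\Td(h')\,\theta''+\theta'\,\ddc\theta''\big)
\end{displaymath}
on the middle term, where $h$ is any metric.
\end{defn}

We have $\Td(v'+v'')=\Td(v')\Td(v'')$. The sum is associative along filtrations, by transitivity. Since Todd forms are invertible, any two of $v'$, $v''$, $v'+v''$ determine the third, and so we may also subtract.

Now let $M$ be a projective manifold and let $\ov E$ be a hermitian bundle on $M$. We put $\lambda(M,E)=\bigotimes_q(\det H^q(M,E))^{(-1)^q}$, and we normalize Quillen metrics as in \cite{BiL}. We denote by $R$ the additive genus of Gillet and Soul\'e which occurs there. It has only components of odd degree.

\begin{defn}\label{defq}
Let $v=(h,\theta)$ be a virtual metric on $TM$, represented with $h$ K\"ahler. For $0\ne\sigma\in\lambda(M,E)$ we put
\begin{displaymath}
\bq(M,v,\ov E)(\sigma)=-\log\|\sigma\|^2_{Q,h}+\int_M\theta\,\ch(\ov E)+\int_M\Td(TM)R(TM)\ch(E).
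\end{displaymath}
We extend $\bq$ additively to formal integral combinations of hermitian bundles.
\end{defn}

\begin{prop}\label{tools}
(i). The function $\bq(M,v,\ov E)$ does not depend on the representative of $v$. A change of the metric of $E$ adds $\int_M\Td(v)\wt\ch$ to it.

(ii). Let $Y\subset M$ be a smooth divisor, with $\ov L$, $\ell$ and $x$ as above. Give $TY$ the virtual metric $v-\ov L$ defined by the normal sequence. Under the isomorphism $\lambda(Y,E)=\lambda(M,E)\otimes\lambda(M,E\otimes L^{-1})^{-1}$ we have
\begin{displaymath}
\bq(Y,v-\ov L,\ov E)=\bq(M,v,\ov E)-\bq(M,v,\ov E\otimes\ov L^{-1})+\int_M\ell\,\frac{\Td(v)\,\ch(\ov E)}{\Td(x)}.
\end{displaymath}
\end{prop}
\begin{proof}
Part (i) is the anomaly formula \cite[I, Theorems 0.2 and 0.3]{BGS1}. For $\theta=0$, part (ii) is the immersion formula \cite[Theorem 6.1]{BiL}, with the Bott-Chern current of the resolution computed by \cite[Theorem 3.17]{BGS2} (compare \cite[(5.5)]{Yo}). The term on $Y$ which contains $\wt\Td$ of the normal sequence is absorbed by $v-\ov L$, and the terms which contain $R$ are absorbed by Definition~\ref{defq}. A non-zero $\theta$ adds $\int_Y\theta\,\ch(\ov E)/\Td(x)$ to the left-hand side. It adds $\int_M(x\theta+\ell\,\ddc\theta)\ch(\ov E)/\Td(x)$ to the right-hand side, and this is the same number.
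\end{proof}

\section{Gluing of Quillen metrics}
The aim of this section is to compute the limit of the Quillen metric along a semistable degeneration. We first describe the virtual metrics carried by the components.

\begin{defn}\label{pair}
A logarithmic pair $(M,D)$ is a projective manifold $M$ of pure dimension $m$, with a finite family $(D_j)_{j\in\mathcal J}$ of smooth divisors whose sum $D$ is reduced and has simple normal crossings. The $D_j$ may be empty or disconnected. For $J\subset\mathcal J$ we put
\begin{displaymath}
D_J=\bigcap_{j\in J}D_j,\qquad\partial D_J=\sum_{k\notin J}D_J\cap D_k,\qquad D_J^\circ=D_J\setminus\partial D_J.
\end{displaymath}
We write $T=T_M(-\log D)$, $V=T^\vee$, $T_J=T_{D_J}(-\log\partial D_J)$ and $L_j=\OO(D_j)$.
\end{defn}

Let $\mathcal A$ be the Atiyah bundle of the family $(L_j)$. Its sections are the families $(\nabla_j)$ of first order operators on the $L_j$ which have a common symbol $\xi\in TM$. The symbol and the map $(\nabla_j)\mapsto(\nabla_js_j)$ give exact sequences
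\begin{equation}\label{atiyah}
0\to\OO^{\mathcal J}\to\mathcal A\to TM\to0,\qquad0\to T\to\mathcal A\to\bigoplus_jL_j\to0.
\end{equation}
The last map is onto because the $D_j$ are transversal, and the symbol identifies its kernel with $T$. Given metrics on $T$ and on the $L_j$, we obtain the \emph{logarithmic virtual metric} $\ov T+\bigoplus\ov L_j-\ov\OO^{\mathcal J}$ on $TM$. Its Todd form is $\Td(\ov T)\prod\Td(x_j)$.

We now fix the following setting. Let $f:\X\to S$ be a morphism from a projective manifold of dimension $n+1\ge2$ onto a compact Riemann surface. Let $t$ be a coordinate on a small disc $\Delta\subset S$, and regard $f$ as a function on $\mathcal U=f^{-1}(\Delta)$. We assume that $f$ is smooth over $\Delta\setminus\{0\}$ and that $X_0=D_1+\cdots+D_r$ is reduced, with simple normal crossings. Each $(D_i,\partial D_i)$ is a logarithmic pair.

In this setting, $T$ denotes the kernel of ${\rm d}f/f$ on $T_{\mathcal U}(-\log X_0)$. It is a bundle of rank $n$ which restricts to $TX_t$ on $X_t$, and to the logarithmic tangent bundle on $D_i$. We choose a metric on $T$, and metrics on the $L_i=\OO(D_i)$ such that $\sum\ell_i=\log|f|^2$ near $X_0$. For a smooth form $\alpha$ and $i\ne j$, we put
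\begin{displaymath}
\Lambda_{ij}(\alpha)=\int_{D_j}\ell_i\,\alpha-\int_{D_i}\ell_j\,\alpha.
\end{displaymath}

\begin{lem}\label{limit}
Let $\alpha$ be a smooth $(n,n)$-form on $\mathcal U$. As $t\to0$, we have $\int_{X_t}\alpha\to\sum_i\int_{D_i}\alpha$ and
\begin{displaymath}
\int_{X_t}\ell_i\,\alpha=\log|t|^2\int_{D_i}\alpha+\sum_{j\ne i}\Lambda_{ij}(\alpha)+o(1).
\end{displaymath}
\end{lem}
\begin{proof}
We may assume that $\alpha$ is supported in a chart in which $f=z_1\cdots z_k$ and $D_a=\{z_a=0\}$ for $a\le k$. Let $R_a\subset X_t$ be the set where $|z_a|\le|z_b|$ for all $b\le k$. It is the graph of $z_a=t/\prod_{b\ne a}z_b$ over a subset of $D_a$, and the derivatives of this function have absolute values $|z_a/z_b|\le1$. By dominated convergence,
\begin{displaymath}
\int_{R_a}\alpha\to\int_{D_a}\alpha,\qquad\int_{R_a}\ell_j\alpha\to\int_{D_a}\ell_j\alpha\quad(j\ne a).
\end{displaymath}
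The first limit holds with an error $O(|t|^\epsilon)$ for some $\epsilon>0$. Indeed, this is clear if $k=1$. If $k\ge2$, the function $z_a$ and its derivatives are $O(|t|^{1/4})$ on the part of $D_a$ where all the $|z_b|$, $b\ne a$, exceed $|t|^{1/2k}$, and the rest of $D_a$ has volume $O(|t|^{1/k})$. It remains to write $\ell_i=\log|t|^2-\sum_{j\ne i}\ell_j$ on $R_i$.
\end{proof}

We need some universal power series in $x_1,\dots,x_r$. Put $x=\sum x_k$, $x_{<i}=\sum_{k<i}x_k$, $x_{>i}=\sum_{k>i}x_k$, and
\begin{displaymath}
\Phi=\frac{\prod_k\Td(x_k)}{\Td(x)},\qquad\Phi_i=e^{-x_{<i}}\prod_{k\ne i}\Td(x_k).
\end{displaymath}
We have $\sum_ix_i\Phi_i=(1-e^{-x})\prod_k\Td(x_k)=x\Phi$, that is, $\sum_ix_i(\Phi-\Phi_i)=0$. By the exactness of the Koszul complex, we can choose, degree by degree, series $P_i$ and $Q_{ij}=-Q_{ji}$ such that
\begin{equation}\label{series}
\Phi-1=\sum_ix_iP_i,\qquad\Phi-\Phi_i=\sum_jx_jQ_{ij}.
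\end{equation}
We put $W_{ij}=P_i-P_j+Q_{ij}$.

Let us make the lowest terms explicit. With $y_i=x_{>i}-x_{<i}$ we have, up to degree two,
\begin{displaymath}
\Phi=1+\frac1{24}\Big(x^2-\sum_kx_k^2\Big),\qquad\Phi-\Phi_i=-\frac{y_i}2-\frac{y_i^2}8+\frac{x^2-x_i^2}{24}.
\end{displaymath}
In the last expression the coefficients of $x_i^2$, $x_ix_j$ and $x_j^2$ are $0$, $\frac1{12}$ and $-\frac1{12}$. The coefficient of $x_jx_k$ is $\frac13$ if $i$ lies between $j$ and $k$, and $-\frac16$ otherwise. So we may and shall take, up to degree one and for $i<j$,
\begin{equation}\label{low}
\begin{gathered}
P_i=\frac{x-x_i}{24},\qquad Q_{ij}=-\frac12+\frac{x_i-x_j}{12}+\frac{x_{<i}-x_{>j}}6,\\
W_{ij}=-\frac12+\frac{x_i-x_j}{24}+\frac{x_{<i}-x_{>j}}6.
\end{gathered}
\end{equation}

\begin{lem}\label{total}
There is a virtual metric $v$ on $T\X|_{\mathcal U}$, with Todd form $\Td(\ov T)\prod\Td(x_j)$, which has the following properties.

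(i). The virtual metric $v-\ov L_i$ on $TD_i$ is the logarithmic virtual metric.

(ii). Let $t\ne0$ be small, and give the normal bundle $\mathcal N$ of $X_t$ the metric for which $|{\rm d}f|=1$. Then $v-\ov{\mathcal N}$ is represented by the metric of $T$ and the class $-\Td(\ov T)\sum_i\ell_iP_i$.
\end{lem}
\begin{proof}
Let $\mathcal A$ be the Atiyah bundle of $(L_1,\dots,L_r)$ on $\mathcal U$. Let $\mathcal A^0\subset\mathcal A$ consist of the families which kill the frame $s_1\cdots s_r/f$ of $\bigotimes L_j$. These are the families such that
\begin{equation}\label{trace}
\sum_j\nabla_js_j/s_j=\xi(f)/f.
\end{equation}
Let $\OO^r_0\subset\OO^r$ be the kernel of the sum. We give it a constant metric for which its integral lattice has covolume one. The sequences \eqref{atiyah} induce exact sequences
\begin{displaymath}
0\to\OO^r_0\to\mathcal A^0\to T\X\to0,\qquad0\to T\to\mathcal A^0\to\bigoplus_jL_j\to0,
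\end{displaymath}
and we put $v=\ov T+\bigoplus\ov L_j-\ov\OO^r_0$.

On $D_i$, the map $\mathcal A^0\to L_i$ is the symbol followed by the projection onto the normal bundle. By forgetting $\nabla_i$, we identify its kernel with the Atiyah bundle of the pair $(D_i,\partial D_i)$. The two sequences above induce on this kernel the sequences \eqref{atiyah} of that pair, and $\OO^r_0\cong\OO^{r-1}$ preserves volumes. So (i) follows by associativity.

On $X_t$, we trivialize $L_j$ by $s_j$ and we use ${\rm d}f$ to identify $\mathcal N$ with $\OO$. By \eqref{trace}, the map $\mathcal A^0\to\mathcal N$ factors through $\bigoplus L_j=\OO^r$ as $(a_j)\mapsto t\sum a_j$, and its kernel is $T\oplus\OO^r_0$. Hence $v-\ov{\mathcal N}=\ov T+\varepsilon$, where $\varepsilon=\bigoplus\ov L_j-\ov\OO^r_0-\ov{\mathcal N}$ is a virtual metric on the zero bundle. The frame $t$ of $\mathcal N$ has squared norm $e^{\sum\ell_j}$, so we may identify $\ov{\mathcal N}$ with $\bigotimes\ov L_j$, this frame going to $\prod s_j$. For the metrics with $|s_j|=1$, the same construction gives $\varepsilon=0$. Therefore $\varepsilon$ is the Bott-Chern class of $\Phi$ for the passage from these flat metrics to the given ones. By \eqref{series} and the product rule, it equals $-\sum\ell_iP_i$.
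\end{proof}

Let $\ov E$ be a hermitian bundle on $\X$, and put $E_i=E\otimes L_1^{-1}\otimes\cdots\otimes L_{i-1}^{-1}$. The filtration of $E|_{X_0}$ by the images of the $E_i$ gives
\begin{equation}\label{filt}
\lambda(X_0,E)=\bigotimes_i\lambda(D_i,E_i).
\end{equation}

\begin{thm}\label{glueQ}(Gluing formula)
Let $\sigma$ be a holomorphic frame of $\det Rf_*E$ near $0$, and write $\sigma(0)=\bigotimes\sigma_i$ by \eqref{filt}. Let $v_i$ be the logarithmic virtual metric of $D_i$, and put $\Theta=\Td(\ov T)\ch(\ov E)$. Then, as $t\to0$,
\begin{align*}
\bq(X_t,\ov T,\ov E)(\sigma(t))={}&\Big(\sum_i\int_{D_i}P_i\Theta\Big)\log|t|^2+\sum_i\bq(D_i,v_i,\ov E_i)(\sigma_i)\\
&+\sum_{i<j}\Lambda_{ij}(W_{ij}\Theta)+o(1).
\end{align*}
\end{thm}
\begin{proof}
The statement involves the metrics only near $X_0$. Let $\rho$ be a cut-off function which equals $1$ near $X_0$ and is supported in a small compact neighbourhood of $X_0$. Replacing $\ell_i$ by $\rho\ell_i$, we may assume that the $\ell_i$ have compact support in $\mathcal U$ and that $\sum\ell_i=\rho\log|f|^2$. We give $\mathcal L_t=\OO(X_t)$ the metric for which the logarithm of the squared norm of the canonical section is $\rho\log|f-t|^2$. Then $\ov{\mathcal L}_0=\bigotimes\ov L_i$. We represent $v$ by a K\"ahler metric of $\X$ and a form on $\mathcal U$, and we cut off this form outside a neighbourhood of the support of $\rho$. This gives a virtual metric on $T\X$, still denoted by $v$.

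Using $\lambda(X_t,E)=\lambda(\X,E)\otimes\lambda(\X,E\otimes\mathcal L_t^{-1})^{-1}$, we define for all small $t$
\begin{displaymath}
\bq_t=\bq(\X,v,\ov E)-\bq(\X,v,\ov E\otimes\ov{\mathcal L}_t^{-1})+\int_\X\rho\log|f-t|^2\,\frac{\Td(v)\,\ch(\ov E)}{\Td(\ov{\mathcal L}_t)}.
\end{displaymath}
The function $\bq_t(\sigma(t))$ is continuous at $t=0$. Indeed, the above isomorphism is holomorphic in $t$ by \cite{KM}, the Quillen metric of the family $E\otimes\mathcal L_t^{-1}$ on the fixed manifold $\X$ is smooth in $t$ by \cite[III]{BGS1}, and $\log|f-t|^2\to\log|f|^2$ in $L^1_{\rm loc}$.

For $t\ne0$, Proposition~\ref{tools} (ii) and Lemma~\ref{total} (ii) give $\bq(X_t,\ov T,\ov E)=\bq_t+\sum_i\int_{X_t}\ell_iP_i\Theta$. By Lemma~\ref{limit}, the last sum equals
\begin{displaymath}
\Big(\sum_i\int_{D_i}P_i\Theta\Big)\log|t|^2+\sum_{i<j}\Lambda_{ij}\big((P_i-P_j)\Theta\big)+o(1).
\end{displaymath}
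On the other hand, Proposition~\ref{tools} (ii) and Lemma~\ref{total} (i) give
\begin{displaymath}
\bq(D_i,v_i,\ov E_i)=\bq(\X,v,\ov E_i)-\bq(\X,v,\ov E_{i+1})+\int_\X\ell_i\Phi_i\Theta.
\end{displaymath}
We sum over $i$ and note that $\ov E_{r+1}=\ov E\otimes\ov{\mathcal L}_0^{-1}$. By \eqref{series} and \eqref{star},
\begin{align*}
\bq_0-\sum_i\bq(D_i,v_i,\ov E_i)&=\sum_i\int_\X\ell_i(\Phi-\Phi_i)\Theta\\
&=\sum_{i<j}\int_\X(\ell_ix_j-\ell_jx_i)Q_{ij}\Theta=\sum_{i<j}\Lambda_{ij}(Q_{ij}\Theta).
\end{align*}
Adding these formulas, we get the statement.
\end{proof}

\section{BCOV metrics of logarithmic pairs}
In this section, we shall attach a metrized line to a logarithmic pair with a volume form. For a bundle $T$ of rank $m$ with dual $V$, we put $F=\sum_p(-1)^pp\,\wedge^pV$ and we write $c_k$ for $c_k(T)$. In terms of Chern roots $\xi_a$, the series $\Td(T)\ch(F)$ is the derivative at $y=1$ of $\prod_a\xi_a(1-ye^{-\xi_a})/(1-e^{-\xi_a})$. Hence, as an identity of invariant power series,
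\begin{equation}\label{theta}
\Td(T)\ch(F)=-c_{m-1}+\frac m2c_m-\frac1{12}c_1c_m+(\text{terms of degree}>m+1).
\end{equation}

\begin{defn}\label{datum}
A logarithmic Calabi-Yau datum $\Xi=(M,D,\epsilon,\omega)$ consists of a logarithmic pair of dimension $m\ge1$, of signs $\epsilon_j=\pm1$ for $j\in\mathcal J$, and of a meromorphic section $\omega$ of $\det V=K_M(D)$ whose divisor is a combination of the $D_j$. A framing of $\Xi$ is a choice, for each $j$, of a metric on the normal bundle $\mathcal N_j=L_j|_{D_j}$ and of a metric on $T_j$. With $D^-=\sum_{\epsilon_j=-1}D_j$, the BCOV line of $\Xi$ is
\begin{displaymath}
\lambda(\Xi)=\lambda(M,F(-D^-))=\bigotimes_p\lambda\big(M,\Omega^p_M(\log D)(-D^-)\big)^{(-1)^pp}.
\end{displaymath}
\end{defn}

Choose metrics on $T$, on the $L_j$ and on the $T_J$. They induce a framing, and every framing is obtained in this way. On $D_J$, the vector fields $z_j\partial/\partial z_j$, $j\in J$, define the residue sequence
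\begin{displaymath}
0\to\OO^J\to T|_{D_J}\to T_J\to0.
\end{displaymath}
Let $e^k_J$ be the opposite of its Bott-Chern class for $c_k$, the metric on $\OO^J$ being the standard one. Thus $\ddc e_J^k=c_k(\ov T)-c_k(\ov T_J)$. If $k>m-|J|$, the class $e^k_J$ does not depend on the metric of $T_J$.

For a hermitian line bundle $\ov L$ on $M$ and a meromorphic section $s$ with divisor $\sum a_jD_j$, we define the regularized integral
\begin{equation}\label{defI}
I_M(\ov L,s)=\int_M\log|s|^2\,c_m(\ov T)-\sum_ja_j\int_{D_j}e_j^m.
\end{equation}
It is additive in $(\ov L,s)$. For $j\ne k$ we also put
\begin{align*}
u_{jk}&=\int_M\ell_jx_k\,c_{m-1}(\ov T)+\int_{D_j}\ell_k\,c_{m-1}(\ov T)-\int_{D_{jk}}e_{jk}^{m-1},\\
u_{jj}&=\int_M\ell_jx_j\,c_{m-1}(\ov T)-\int_{D_j}x_j\,e_j^{m-1}.
\end{align*}
By \eqref{star}, $u_{jk}=u_{kj}$.

\begin{defn}\label{defb}
Let $v$ be the logarithmic virtual metric on $TM$. On the non-zero elements of $\lambda(\Xi)$ we put $\bb(\Xi)=\bq(M,v,\ov{F(-D^-)})+{\rm Cor}(\Xi)$, where
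\begin{displaymath}
{\rm Cor}(\Xi)=\frac1{12}I_M(\det\ov V,\omega)+\frac m4\sum_j\epsilon_jI_M(\ov L_j,s_j)-\frac1{12}\sum_ju_{jj}-\frac14\sum_{j<k}\epsilon_j\epsilon_ku_{jk}.
\end{displaymath}
The BCOV metric is the metric on $\lambda(\Xi)$ with squared norm $e^{-\bb(\Xi)}$.
\end{defn}

\begin{prop}\label{indep}
The function $\bb(\Xi)$ depends only on $\Xi$ and on the framing. A change of framing adds to it the number
\begin{displaymath}
-\frac1{12}\sum_j\int_{D_j}\big(c_1(\mathcal N_j)\,c_{m-1}(T_j)\big)^{\sim}.
\end{displaymath}
Moreover, a change of the metrics on $L$ and $T$ adds $-\int_M(c_1(L)c_m)^\sim$ to $I_M(\ov L,s)$.
\end{prop}
\begin{proof}
We change one metric at a time. If the metric of $T$ changes, then $c_k(\ov T)$ increases by $\ddc\wt c_k$ and $e^k_J$ increases by $\wt c_k$. We integrate by parts with the Poincar\'e-Lelong formula. All the terms on $D_j$ and $D_{jk}$ cancel, and $I_M(\ov L,s)$, $u_{jk}$, $u_{jj}$ increase by
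\begin{displaymath}
-\int_Mc_1(\ov L)\,\wt c_m,\qquad-\int_Mx_jx_k\,\wt c_{m-1},\qquad-\int_Mx_j^2\,\wt c_{m-1}.
\end{displaymath}
If the metric of $L$ is multiplied by $e^{-\varphi}$, then $I_M(\ov L,s)$ increases by $-\int_M\varphi c_m$. This proves the last assertion.

If the metric of $L_j$ is multiplied by $e^{-\varphi}$, then $u_{jk}$ increases by $-\int_M\varphi x_kc_{m-1}$. With $x'_j=x_j+\ddc\varphi$, the number $u_{jj}$ increases by
\begin{displaymath}
-\int_M\varphi(x_j+x'_j)c_{m-1}+\int_{D_j}\varphi\,(c_{m-1}-\ddc e_j^{m-1}),
\end{displaymath}
and the form in the last bracket is $c_{m-1}(\ov T_j)$. Finally, a change of the metric of $T_j$ affects only $u_{jj}$, which increases by $\int_{D_j}x_j\wt c_{m-1}(T_j)$. So, in every case, $u_{jk}$ increases by $-\int_M(x_jx_kc_{m-1})^\sim$, and $u_{jj}$ increases by
\begin{displaymath}
-\int_M(x_j^2c_{m-1})^\sim+\int_{D_j}\big(c_1(\mathcal N_j)c_{m-1}(T_j)\big)^\sim.
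\end{displaymath}

By Proposition~\ref{tools} (i) and the product rule, the term $\bq$ increases by $\int_M\wt\Psi$, where $\Psi$ is the component of degree $m+1$ of
\begin{displaymath}
\Td(T)\ch(F)\prod_je^{\epsilon_jx_j/2}\frac{x_j/2}{\sinh(x_j/2)}.
\end{displaymath}
By \eqref{theta},
\begin{displaymath}
\Psi=-\frac1{12}c_1c_m+\frac m4\sum_j\epsilon_jx_jc_m-\frac1{12}\sum_jx_j^2c_{m-1}-\frac14\sum_{j<k}\epsilon_j\epsilon_kx_jx_kc_{m-1}.
\end{displaymath}
Since $c_1(\det V)=-c_1$, the four terms of ${\rm Cor}(\Xi)$ cancel the four terms of $\int_M\wt\Psi$. Only the stated boundary term remains.
\end{proof}

\begin{rem}\label{closed}
If $D$ is empty, then $c_1(M)=0$, so the $R$-genus term in Definition~\ref{defq} vanishes by \eqref{theta}. We get $\bb=-\log\|\cdot\|_Q^2+\frac1{12}\int_M\log|\omega|^2c_m$. Up to the factor which normalizes $\omega$, this is the Quillen-BCOV metric of \cite{FLY,EFM}.
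\end{rem}

\section{Gluing of BCOV metrics}
We return to the degeneration of Section 3, and we assume from now on that the $X_t$, $t\ne0$, are connected and have trivial canonical bundle. Put $V=T^\vee$, and let $\omega$ be a generator of the line bundle $f_*\det V$ near $0$. Then ${\rm div}\,\omega=\sum a_iD_i$, with $a_i\ge0$ and $\min a_i=0$. We obtain the data
\begin{displaymath}
\Xi_t=(X_t,\emptyset,\emptyset,\omega|_{X_t}),\qquad\Xi_i=(D_i,\partial D_i,\epsilon,\omega_i),
\end{displaymath}
where $\omega_i=(f^{-a_i}\omega)|_{D_i}$ and where $D_{ij}\subset D_i$ has the sign of $j-i$. The lines $\lambda(\Xi_t)$ form the line bundle $\lambda(F)=\bigotimes_p(\det Rf_*\wedge^pV)^{(-1)^pp}$. By \eqref{filt}, its fibre at $0$ is $\bigotimes_i\lambda(\Xi_i)$.

We say that framings of the $\Xi_i$ are \emph{compatible} if, for all $i\ne j$, those of $\Xi_i$ and $\Xi_j$ use the same metric on $T_{ij}$. Near $D_{ij}=\{z_i=z_j=0\}$ we can write $f=gz_iz_j$. The Hessian ${\rm d}^2f=g\,{\rm d}z_i\otimes{\rm d}z_j$ is a section of $(L_i\otimes L_j)^{-1}|_{D_{ij}}$ with divisor $\partial D_{ij}$. Compatible framings give metrics on this line bundle and on $T_{ij}$, and we define
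\begin{equation}\label{gamma}
\gamma_{ij}=I_{D_{ij}}\big((\ov L_i\otimes\ov L_j)^{-1},{\rm d}^2f\big).
\end{equation}
We also put
\begin{equation}\label{kappa}
\kappa=\frac1{12}\Big(\sum_{i<j}\chi(D_{ij}^\circ)-\sum_ia_i\chi(D_i^\circ)\Big).
\end{equation}

\begin{thm}\label{glueB}
Let $\sigma$ be a holomorphic frame of $\lambda(F)$, with $\sigma(0)=\bigotimes\sigma_i$. For any compatible framings we have, as $t\to0$,
\begin{displaymath}
\bb(\Xi_t)(\sigma(t))=-\kappa\log|t|^2+\sum_i\bb(\Xi_i)(\sigma_i)+\frac1{12}\sum_{i<j}\gamma_{ij}+o(1).
\end{displaymath}
\end{thm}
\begin{proof}
By Proposition~\ref{indep}, the right-hand side does not depend on the compatible framings. So we may use the metrics on $T$ and on the $L_i$ chosen in Section 3, with arbitrary metrics on the $T_I$. We have $\sum x_i=0$ near $X_0$. The bundle $V$ extends to a coherent sheaf on $\X$, and after blowing up $\X$ away from $\mathcal U$ it extends to a vector bundle. We may therefore apply Theorem~\ref{glueQ} to $F$, with $\Theta$ given by \eqref{theta}. We write $c=c_{n-1}(\ov T)$ and $c_n=c_n(\ov T)$.

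\emph{Step 1: the divergent terms.} The logarithmic Gauss-Bonnet formula gives $\int_{D_i}c_n=\chi(D_i^\circ)$ and $\int_{D_{ij}}c=\chi(D_{ij}^\circ)$. By \eqref{low},
\begin{displaymath}
\sum_i\int_{D_i}P_i\Theta=-\frac1{24}\sum_i\sum_{j\ne i}\int_{D_i}x_jc=-\frac1{12}\sum_{i<j}\chi(D_{ij}^\circ).
\end{displaymath}
Write $\log|\omega|^2=\varphi+\sum a_i\ell_i$ with $\varphi$ smooth. On $D_i$ we have $\log|\omega_i|^2=\varphi+\sum_{j\ne i}(a_j-a_i)\ell_j$. So Lemma~\ref{limit} gives
\begin{displaymath}
\int_{X_t}\log|\omega|^2c_n=\Big(\sum_ia_i\chi(D_i^\circ)\Big)\log|t|^2+\sum_i\int_{D_i}\log|\omega_i|^2c_n+o(1).
\end{displaymath}
Put $\Gamma=\sum_{i<j}\Lambda_{ij}(W_{ij}\Theta)$. It remains to prove that
\begin{equation}\label{goal}
\Gamma+\frac1{12}\sum_i\int_{D_i}\log|\omega_i|^2c_n-\sum_i{\rm Cor}(\Xi_i)=\frac1{12}\sum_{i<j}\gamma_{ij}.
\end{equation}

\emph{Step 2: the term $\Gamma$.} For $j\ne i$ and any $k$, put $[i;j,k]=\int_{D_i}\ell_jx_kc$. For distinct $i,j,k$, put
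\begin{displaymath}
Z_{ij;k}=\int_{D_{ij}}\ell_kc,\qquad G_{i;jk}=[i;j,k]+Z_{ij;k}.
\end{displaymath}
By \eqref{star} on $D_i$, the number $G_{i;jk}$ is symmetric in $j$ and $k$. Since $\sum_k[i;j,k]=0$, we have
\begin{align*}
\Lambda_{ij}((x_i-x_j)c)&=2[i;j,j]+2[j;i,i]+\sum_{k\ne i,j}\big([i;j,k]+[j;i,k]\big),\\
\Lambda_{ij}(x_kc)&=G_{j;ik}-G_{i;jk}\qquad(k\ne i,j).
\end{align*}
We insert these in $\Gamma$, using \eqref{low} and \eqref{theta}. A triple $i<j<k$ contributes
\begin{align*}
&-\frac1{12}(G_{i;jk}+G_{j;ik}+G_{k;ij})+\frac1{12}(Z_{ij;k}+Z_{ik;j}+Z_{jk;i})\\
&\qquad-\frac16(G_{k;ij}-G_{j;ik})+\frac16(G_{j;ik}-G_{i;jk}).
\end{align*}
Therefore
\begin{equation}\label{Gamma}
\begin{aligned}
\Gamma={}&-\frac n4\sum_{i<j}\Lambda_{ij}(c_n)-\frac1{12}\sum_{i\ne j}[i;j,j]\\
&-\frac14\sum_{i<j<k}(G_{i;jk}-G_{j;ik}+G_{k;ij})+\frac1{12}\sum_{i<j}\sum_{k\ne i,j}Z_{ij;k}.
\end{aligned}
\end{equation}

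\emph{Step 3: the correction terms.} On $D_I$ there is an exact sequence $0\to\OO^I_0\to T|_{D_I}\to T_I\to0$, where $\OO_0^I\subset\OO^I$ is the kernel of the sum. For each $i\in I$, it is the residue sequence of $D_I$ regarded as a stratum of $D_i$, once we identify $\OO_0^I$ with $\OO^{I\setminus\{i\}}$. The resulting constant metrics on $\OO^I_0$ have the same determinant. So the corresponding classes do not depend on $i$, and we denote them by $e_I^k$.

In $\sum_i{\rm Cor}(\Xi_i)$, the integral $\int_{D_{ij}}e^n_{ij}$ comes from $D_i$ and from $D_j$ with opposite coefficients, since both $a_j-a_i$ and the sign of $j-i$ are antisymmetric. Hence it disappears. For $i<j<k$, the product of the signs of the two boundary divisors is $+1$ on $D_i$ and on $D_k$, and $-1$ on $D_j$. Writing $e_I=e_I^{n-1}$, we obtain
\begin{align*}
\sum_i{\rm Cor}(\Xi_i)={}&\frac1{12}\sum_i\int_{D_i}\log|\omega_i|^2c_n-\frac n4\sum_{i<j}\Lambda_{ij}(c_n)\\
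&-\frac1{12}\sum_{i\ne j}[i;j,j]+\frac1{12}\sum_{i<j}\int_{D_{ij}}(x_i+x_j)e_{ij}\\
&-\frac14\sum_{i<j<k}\Big(G_{i;jk}-G_{j;ik}+G_{k;ij}-\int_{D_{ijk}}e_{ijk}\Big).
\end{align*}
By \eqref{Gamma} and $x_i+x_j=-\sum_{k\ne i,j}x_k$, the left-hand side of \eqref{goal} is
\begin{equation}\label{rest}
\frac1{12}\sum_{i<j}\sum_{k\ne i,j}\Big(Z_{ij;k}+\int_{D_{ij}}x_ke_{ij}\Big)-\frac14\sum_{i<j<k}\int_{D_{ijk}}e_{ijk}.
\end{equation}

\emph{Step 4: the triple loci.} On $D_{ij}$ we have $c=c_{n-1}(\ov T_{ij})+\ddc e_{ij}$. By transitivity, $e_{ijk}-e_{ij}|_{D_{ijk}}$ is the class, for $c_{n-1}$, of the residue sequence of $D_{ijk}$ in the pair $(D_{ij},\partial D_{ij})$. Hence
\begin{displaymath}
Z_{ij;k}+\int_{D_{ij}}x_ke_{ij}=\int_{D_{ij}}\ell_k\,c_{n-1}(\ov T_{ij})+\int_{D_{ijk}}e_{ij}=I_{D_{ij}}(\ov L_k,s_k)+\int_{D_{ijk}}e_{ijk}.
\end{displaymath}
Each triple occurs three times in the first sum of \eqref{rest}, so the integrals of $e_{ijk}$ cancel. Finally $\log|{\rm d}^2f|^2=\sum_{k\ne i,j}\ell_k$ on $D_{ij}$, whence $\sum_{k\ne i,j}I_{D_{ij}}(\ov L_k,s_k)=\gamma_{ij}$. This proves \eqref{goal}.
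\end{proof}

\section{Hodge norms and their degeneration}
The BCOV invariant compares the BCOV metric with a norm defined by integral cohomology (cf. \cite{EFM,FZ}). We shall define this norm for logarithmic pairs and determine its limit, with the exact constant.

Let $H$ be a rational Hodge structure of pure weight $w$, with a lattice $H_\Z$. We give $\det H_\C$ the absolute value for which $(2\pi)^{w/2}H_\Z$ has covolume one. Put $\mu(H)=\bigotimes_p(\det\Gr_F^pH)^p$. The Hodge decomposition gives $\mu(H)\otimes\ov{\mu(H)}=(\det H_\C)^w$, and we define the \emph{Hodge norm} by $\|\sigma\|_H^2=|\sigma\otimes\ov\sigma|$. On cohomology groups we use the lattice of integral classes, and on a Tate twist $H(-a)$ the lattice $(2\pi i)^{-a}H_\Z$. For a projective manifold $Y$, we thus get a norm on
\begin{displaymath}
\lambda^a(Y):=\bigotimes_p\lambda(Y,\Omega_Y^p)^{(-1)^p(p+a)}=\bigotimes_k\mu\big(H^k(Y)(-a)\big)^{(-1)^k}.
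\end{displaymath}

Now let $(M,D)$ be a logarithmic pair. For each $j$, the sheaf $\Omega^p_M(\log D)$ has the filtration
\begin{displaymath}
\Omega^p_M(\log D)(-D_j)\subset\Omega_M^p(\log(D-D_j))\subset\Omega^p_M(\log D).
\end{displaymath}
In local coordinates these subsheaves are generated by monomial forms, so they generate a distributive lattice. Its multigraded pieces, which we call \emph{blocks}, are indexed by the pairs $K\subset J\subset\mathcal J$. The block $(J,K)$ lies in the first step for $j\notin J$, in the second graded piece for $j\in J\setminus K$, and in the third for $j\in K$. The residue along $D_K$, followed by the pull-back to $D_J$, identifies it with $\mathcal E_J^{p-|K|}$, where
\begin{displaymath}
\mathcal E^p_J=\Omega^p_{D_J}(\log\partial D_J)(-\partial D_J).
\end{displaymath}
The determinant of the cohomology of any subquotient formed from this lattice is the product of those of its blocks. By distributivity, this isomorphism does not depend on the order in which the filtrations are refined.

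Put $\lambda_c^a(J)=\bigotimes_p\lambda(D_J,\mathcal E_J^p)^{(-1)^p(p+a)}$. The blocks of $\Omega^p_{D_J}$ are the $\mathcal E^p_{J'}$ with $J'\supset J$, so $\lambda^a(D_J)=\bigotimes_{J'\supset J}\lambda_c^a(J')$. By descending induction on $J$, there are unique norms on the $\lambda^a_c(J)$ for which all these isomorphisms are isometries.

\begin{defn}\label{hodge}
The Hodge norm on $\lambda(\Xi)$ is the norm given by the decomposition into blocks
\begin{displaymath}
\lambda(\Xi)=\bigotimes_{K\subset J\subset\{j\,:\,\epsilon_j=1\}}\lambda_c^{|K|}(J)^{(-1)^{|K|}}.
\end{displaymath}
\end{defn}

For the degeneration, we recall the following results of W. Schmid and J. Steenbrink (cf. \cite{Sc}, \cite{St} and \cite[Chapter 11]{PS}). Let $H^k$ be the cohomology of a nearby fibre, let $N$ be the logarithm of the monodromy, and let $(W,F)$ be the limit mixed Hodge structure. The map $N^l:\Gr^W_{k+l}H^k\to\Gr^W_{k-l}H^k$ is bijective. The Hodge filtration extends by subbundles to the canonical extension of $H^k$, with graded pieces $R^{k-p}f_*\wedge^pV$. The sheaf $\wedge^pV|_{X_0}$ has the resolution
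\begin{displaymath}
A^{p,q}=\Omega_\X^{p+q+1}(\log X_0)/W_q\qquad(q\ge0).
\end{displaymath}
Here $W_q$ consists of the forms with at most $q$ logarithmic poles, and the augmentation and the differential are the product with ${\rm d}f/f$. The filtration of these complexes by the number of poles computes the Hodge graded pieces of the weight spectral sequence
\begin{displaymath}
E_1^{-l,w}=\bigoplus_{q\ge\max(0,-l)}\ \bigoplus_{|I|=l+2q+1}H^{w-2l-2q}(D_I)(-l-q)\ \Longrightarrow\ H^{w-l}.
\end{displaymath}
This is a spectral sequence of rational Hodge structures, and it degenerates at $E_2$. We obtain isomorphisms
\begin{equation}\label{twonorms}
\lambda(F)_0=\bigotimes_{k,w}\mu(\Gr^W_wH^k)^{(-1)^k}=\bigotimes_{l,w}\mu(E_1^{-l,w})^{(-1)^{w-l}}.
\end{equation}
The lattice of $H^k$ induces a lattice on each $\Gr^W_wH^k$. So the two products in \eqref{twonorms} define two norms on $\lambda(F)_0$, which we denote by $\|\cdot\|_{\rm gr}$ and $\|\cdot\|_1$.

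\begin{lem}\label{compare}
Under the isomorphism $\lambda(F)_0=\bigotimes_i\lambda(\Xi_i)$, the norm $\|\cdot\|_1$ is the product of the Hodge norms.
\end{lem}
\begin{proof}
We use the blocks of the pair $(\X,X_0)$. Those of $A^{p,q}$ are the $(J,K)$ with $|K|>q$. The graded pieces of $A^{p,q}$ for the number of poles are the sheaves $\Omega_{D_K}^{p+q+1-|K|}$. So, by the definition of the norms on the $\lambda_c^a(J)$, the norm $\|\cdot\|_1$ is the one given by the decomposition of all the $A^{p,q}$ into blocks.

We filter the exact complex $0\to\wedge^pV|_{X_0}\to A^{p,0}\to A^{p,1}\to\cdots$ by the images of the sections which are divisible by $s_1\cdots s_{i-1}$. On the first term this is the filtration used in \eqref{filt}. Let $Y^{-1}\to Y^0\to\cdots$ be the $i$-th graded complex, and put
\begin{displaymath}
\Omega_i^p=\Omega^p_{D_i}(\log\partial D_i)\Big(-\sum_{j<i}D_{ij}\Big).
\end{displaymath}
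Then $Y^{-1}=\Omega_i^p$, and for $q\ge0$ the blocks of $Y^q$ are those of $A^{p,q}$ with $\min J=i$. For $q\ge0$, let $B^q\subset Y^q$ be the image of the forms with no pole along $D_i$, and put $B^{-1}=Y^{-1}$. The pull-back to $D_i$ and the residue along $D_i$ give
\begin{displaymath}
B^q=\Omega_i^{p+q+1}/W_q,\qquad Y^{q+1}/B^{q+1}=\Omega_i^{p+q+1}/W_q\qquad(q\ge-1),
\end{displaymath}
where $W_{-1}=0$. If $\beta$ has no pole along $D_i$, the residue of $({\rm d}f/f)\wedge\beta$ is $\beta|_{D_i}$. Hence the differential induces, up to sign, the identity map $B^q\to Y^{q+1}/B^{q+1}$.

It follows that $Y^q=B^q\oplus{\rm d}B^{q-1}$. So $Y^\bullet$ is exact, and the trivialization of its determinant is the product of these identity maps. For $q\ge0$ they cancel the block $(J,K)$ of $A^{p,q}$, $i\notin K$, against the block $(J,K\cup\{i\})$ of $A^{p,q+1}$. After taking the product over $p$, these two blocks give the normed line $\lambda_c^{|K|-q-1}(J)$ with opposite exponents. For $q=-1$ they identify the remaining blocks with those of $\Omega^p_i$, which define the Hodge norm of $\lambda(\Xi_i)$.
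\end{proof}

We now introduce the topological constants. Let $\rho_w$ be the positive rational number such that the isomorphism
\begin{displaymath}
\bigotimes_l(\det E_1^{-l,w})^{(-1)^{w-l}}=\bigotimes_k(\det\Gr^W_wH^k)^{(-1)^k}
\end{displaymath}
sends an integral generator to $\pm\rho_w$ times an integral generator. Let $\delta_{k,l}$ be the absolute value of the determinant, in integral bases, of $N^l:\Gr^W_{k+l}H^k\to\Gr^W_{k-l}H^k$. Let $p_{k,l}$ be the number of Jordan blocks of size $l+1$ of $N$ on $H^k$, and let $C_l=\prod_{i=0}^l(i!)^{l-2i}$. We put
\begin{equation}\label{nu}
\beta=\sum_k(-1)^k\sum_{l>0}l^2\dim\Gr^W_{k+l}H^k,\qquad\nu=\prod_w\rho_w^w\prod_k\prod_{l>0}\big(\delta_{k,l}^l\,C_l^{p_{k,l}}\big)^{(-1)^k}.
\end{equation}

\begin{prop}\label{hodgelimit}
Let $\sigma$ be a holomorphic frame of $\lambda(F)$, with $\sigma(0)=\bigotimes\sigma_i$. As $t\to0$,
\begin{displaymath}
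\|\sigma(t)\|^2_H=(1+o(1))\,\nu\,(\log|t|^{-2})^\beta\prod_i\|\sigma_i\|_H^2.
\end{displaymath}
\end{prop}
\begin{proof}
Since $\mu\otimes\ov\mu=\det^w$ in weight $w$, we have $\|\cdot\|^2_{\rm gr}=\prod_w\rho_w^w\,\|\cdot\|_1^2$. The powers of $2\pi$ cancel here, because a complex and its cohomology have the same Euler characteristic. By Lemma~\ref{compare}, it is enough to fix $k$ and to show that a frame $\sigma$ of the extension of $\mu(H^k)=\bigotimes_{p=1}^k\det F^p$ satisfies
\begin{equation}\label{onek}
\|\sigma(t)\|_H^2\sim\|\sigma(0)\|^2_{\rm gr}\prod_{l>0}(\log|t|^{-2})^{l^2\dim\Gr^W_{k+l}}\,\delta_{k,l}^l\,C_l^{p_{k,l}}.
\end{equation}

Put $z=(\log t)/2\pi i$ and $y=z-\ov z$, so that $2\pi|y|=\log|t|^{-2}$. With the appropriate sign for $N$, we can write $\sigma=\bigotimes_pe^{zN}\psi_p(t)$. Here $\psi_p(t)$ is a decomposable multivector of $H^k_\C$, holomorphic on the disc, and $\psi_p(0)$ spans the limit $F^p$. Since $\det e^{\ov zN}=1$,
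\begin{displaymath}
\|\sigma(t)\|_H^2=\prod_{p=1}^k\big|e^{yN}\psi_p(t)\wedge\ov{\psi_{k+1-p}(t)}\big|.
\end{displaymath}
Each wedge product is a polynomial in $y$ whose coefficients are smooth in $t$. We shall see that it is a non-zero polynomial for $t=0$, so we may replace $\psi_p(t)$ by $\psi_p(0)$.

Let $I^{a,b}$ be Deligne's splitting, and let $g$ act on $I^{a,b}$ by $|y|^{(a+b-k)/2}$. Then $\det g=1$ and $ge^{yN}=e^{yN/|y|}g$. Moreover $g$ preserves $F^p$, and $\ov{I^{a,b}}\equiv I^{b,a}$ modulo $W_{a+b-1}$. Applying $g$ to a wedge product, we see that it is asymptotic to the corresponding wedge product for the split structure $\Gr^WH^k$, provided that the latter does not vanish. So it remains to compute in the split case.

Choose a basis $\mathcal B$ of $\Gr^WH^k_\C$ which is stable under conjugation and consists of Jordan chains $e,Ne,\dots,N^le$ of vectors of pure Hodge type. We may assume that the $\psi_p(0)$ are wedge products of vectors of $\mathcal B$. If $F^p$ contains exactly the first $\alpha$ vectors of a chain, then $\ov{F^{k+1-p}}$ contains exactly the first $\alpha'=l+1-\alpha$. As $p$ runs from $1$ to $k$, the number $\alpha$ takes each of the values $1,\dots,l$ once. The values $0$ and $l+1$ contribute the factor $1$, and the others contribute
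\begin{displaymath}
\Big|\det\Big(\frac{y^{\alpha'+j-i}}{(\alpha'+j-i)!}\Big)_{0\le i,j<\alpha}\Big|=|y|^{\alpha\alpha'}\prod_{i=0}^{\alpha-1}\frac{i!}{(\alpha'+i)!},
\end{displaymath}
where the entries with $\alpha'+j-i<0$ are zero. The product over $\alpha$ is $C_l|y|^{l(l+1)(l+2)/6}$, and this exponent equals $l^2+(l-2)^2+\cdots$, the sum being over positive terms $l,l-2,\dots$.

Let $b_w$ be the absolute value of the wedge product of the vectors of $\mathcal B$ of weight $w$. Since $\sum_w(w-k)\dim\Gr^W_w=0$, the wedge product of all of $\mathcal B$ has absolute value $\prod_wb_w$ in $\det H^k_\C$. Hence
\begin{displaymath}
\|\sigma(t)\|^2_H\sim\prod_wb_w^k\prod_{l>0}|y|^{l^2\dim\Gr^W_{k+l}}C_l^{p_{k,l}},\qquad\|\sigma(0)\|_{\rm gr}^2=\prod_wb_w^w.
\end{displaymath}
Finally, $N^l$ maps the vectors of $\mathcal B$ of weight $k+l$ onto those of weight $k-l$. So $b_{k-l}/b_{k+l}=(2\pi)^{l\dim\Gr^W_{k+l}}\delta_{k,l}$, and \eqref{onek} follows.
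\end{proof}

\section{The limiting BCOV invariant}
We can now define the numerical invariants and prove our main result. For a holomorphic form $\omega$ of top degree on a projective manifold $Y$ of dimension $m$, we put $\|\omega\|^2=(2\pi)^{-m}|\int_Y\omega\wedge\ov\omega|$ when $Y$ is connected, and we add over the components in general.

\begin{defn}\label{deftau}
The BCOV invariant of a framed logarithmic Calabi-Yau datum $\Xi$ is
\begin{displaymath}
\tau(\Xi)=-\bb(\Xi)(\sigma)-\log\|\sigma\|^2_H,
\end{displaymath}
where $\sigma$ is any non-zero element of $\lambda(\Xi)$. For a Calabi-Yau manifold $X$ with volume form $\omega$, we put
\begin{displaymath}
\tau(X)=\tau(X,\emptyset,\emptyset,\omega)+\frac{\chi(X)}{12}\log\|\omega\|^2.
\end{displaymath}
\end{defn}

By Remark~\ref{closed}, $\tau(X)$ is the logarithmic BCOV invariant in the normalization of \cite{FZ}. It differs from the logarithm of the invariant of \cite{EFM} by an explicit multiple of $\log2\pi$ which depends only on the Betti numbers (cf. \cite[Section 1.1]{FZ}).

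Let $d+1$ be the largest cardinality of a set $I$ such that $D_I\ne\emptyset$ and $a_i=0$ for all $i\in I$. For such a set of cardinality $d+1$, the section $\omega$ restricts to a section $\omega_I$ of $\det V|_{D_I}=K_{D_I}(\partial D_I)$ which vanishes on $\partial D_I$. Thus $\omega_I$ is a holomorphic form on $D_I$. We put
\begin{displaymath}
{\rm vol}=\frac1{d!}\sum_I\|\omega_I\|^2,
\end{displaymath}
the sum being over these sets.

\begin{thm}\label{main}(Formula for the limiting invariant)
Let $f$ be a semistable degeneration of Calabi-Yau manifolds as in Sections 3 and 5, and put $\chi=\chi(X_t)$. Choose any ordering of the components and any compatible framings. Then the expansion \eqref{expansion} holds with $\kappa$ given by \eqref{kappa}, with $\varrho=d\chi/12-\beta$, and with
\begin{displaymath}
\tau_{\lim}=\sum_i\tau(\Xi_i)-\frac1{12}\sum_{i<j}\gamma_{ij}+\frac\chi{12}\log{\rm vol}-\log\nu.
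\end{displaymath}
The numbers $\gamma_{ij}$, $\beta$ and $\nu$ are defined in \eqref{gamma} and \eqref{nu}.
\end{thm}
\begin{proof}
By S. Boucksom and M. Jonsson's asymptotics of volume forms \cite[Theorem A]{BJ}, we have $\|\omega|_{X_t}\|^2\sim{\rm vol}\cdot(\log|t|^{-2})^d$. In our normalization, each of the $d$ factors $i\,{\rm d}z\wedge{\rm d}\ov z/2\pi|z|^2$ integrates to ${\rm d}\log|z|^2$, and $1/d!$ is the volume of the standard simplex. We insert this, Theorem~\ref{glueB} and Proposition~\ref{hodgelimit} in Definition~\ref{deftau}.
\end{proof}

\begin{cor}\label{general}
Let $f$ be any morphism from a projective variety onto a smooth curve whose general fibres are Calabi-Yau manifolds, and let $t$ be a local coordinate at a point of the curve. Let $\tau'_{\lim}$ and $\varrho$ be the numbers given by Theorem~\ref{main} for a semistable model obtained after a base change $t=u^e$. Then the constant term in \eqref{expansion} is $\tau_{\lim}=\tau'_{\lim}-\varrho\log e$.
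\end{cor}
\begin{proof}
A projective semistable model exists by \cite{KKMS}, and it has the same smooth fibres. We have $\log\log|t|^{-2}=\log\log|u|^{-2}+\log e$.
\end{proof}

\begin{rem}
The first three terms of $\tau_{\lim}$ involve only $X_0$, the Hessians ${\rm d}^2f$ and the forms $\omega_i$. They are therefore defined without reference to the nearby fibres. The individual numbers $\tau(\Xi_i)$ depend on the framings and are defined with a choice of signs, but the theorem shows that the total depends on neither. The coefficients $\kappa$ and $\varrho$ are not new. For instance, if all the $a_i$ vanish, \eqref{kappa} is a rewriting of the formula of \cite{EFM} for Kulikov degenerations. We do not prove that $\tau(\Xi_i)$ agrees with a spectral invariant of an asymptotically cylindrical metric such as the one of \cite{CMR}.
\end{rem}

\begin{exa}(Tyurin degenerations)
Assume that $X_0=D_1+D_2$, that $Y=D_{12}$ is connected, and that $a_1=a_2=0$. Then $Y$ is a Calabi-Yau manifold, anticanonical in $D_1$ and in $D_2$, and ${\rm d}^2f$ makes its two normal bundles dual to each other. If we give them dual metrics, then $\gamma_{12}=0$ and
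\begin{align*}
\tau(X_t)={}&\frac{\chi(Y)}{12}\log|t|^2+\Big(\frac\chi{12}-\beta\Big)\log\log|t|^{-2}\\
&+\tau(\Xi_1)+\tau(\Xi_2)+\frac\chi{12}\log\|\omega_{12}\|^2-\log\nu+o(1).
\end{align*}
\end{exa}

\begin{exa}(The Tate curve)
This case provides a check on the normalizations. Let $X_t=\C^*/t^{r\Z}$ with $r\ge2$, and let $\omega={\rm d}z/z$. Each component is $\mathbb P^1$ with boundary $0+\infty$. We frame it by $|{\rm d}z|=1$ at $0$ and $|{\rm d}(1/z)|=1$ at $\infty$, so that $\gamma_{ij}=0$.

Take the flat metric on $T$ with $|z\partial/\partial z|=1$ and the Fubini-Study metrics on $L_0$ and $L_\infty$. The terms $I$ vanish and $u_{jk}=-1$ for all $j,k$, so ${\rm Cor}=\frac16+\frac14\epsilon_0\epsilon_\infty$. On an integral generator, whose Hodge norm is $1$, the arithmetic Riemann-Roch theorem for $\mathbb P^1_\Z$ \cite{GS3} gives $\bq=-\frac16-\frac14\epsilon_0\epsilon_\infty$. Hence $\tau(\Xi_i)=0$. Moreover $\kappa=r/12$, $\beta=-1$ and $\nu=1/r$. So Theorem~\ref{main} reads
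\begin{displaymath}
\tau(X_t)=\frac r{12}\log|t|^2+\log\log|t|^{-2}+\log r+o(1).
\end{displaymath}
This agrees with Kronecker's limit formula, which gives $\tau(\C^*/q^\Z)=\log(|\eta(q)|^4\log|q|^{-2})$, where $\eta$ is the Dedekind function.
\end{exa}

\end{document}
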